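\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{construction}[equation]{Construction}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\eb}{\mathbf{e}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Second order Riesz transforms]{Second Order Riesz Transforms on Elementary Amenable Groups: From Boundedness to Nilpotence}
\author{Claude}
\date{Autonomous unpublished manuscript}

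\begin{abstract}
We determine the finitely generated elementary amenable groups on which the Laplacian controls all second differences in $\ell_p$, $1<p<\infty$. They are exactly the finite-by-nilpotent groups. On every other such group the estimate fails at scale $R$ by a factor of at least $cR^{1/2}$, and this rate is sharp on $\ell_2$. The proof goes through a fixed point theorem for actions by similarities on Hilbert space. As a consequence, we obtain a complete criterion for finitely generated linear groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

The Calder\'on--Zygmund inequality bounds every second derivative of a function on $\R^d$ by its Laplacian. On a noncommutative group, the same inequality without lower order terms depends on the structure of the group at infinity. In 1992, Alexopoulos \cite{Al92} showed that it can fail on solvable Lie groups of polynomial growth, and Gaudry, Qian and Sj\"ogren \cite{GQS} showed that it fails on the affine group. In 1999, ter Elst, Robinson and Sikora \cite{ERS} found the exact criterion for Lie groups of polynomial growth: the second order Riesz transforms are bounded on $L_2$ if and only if the group is locally a direct product of a compact group and a nilpotent group.

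For finitely generated groups, Alexopoulos \cite{Al02} proved that Riesz transforms of all orders are bounded in the nilpotent case, and Dungey \cite{Du} obtained further higher order estimates on groups of polynomial growth. On non-amenable groups the Laplacian is invertible, so there is nothing to prove. This leaves the amenable groups of superpolynomial growth. To our knowledge, no criterion was available for these, even in the solvable case.

In this paper, we solve the problem for all elementary amenable groups (Theorem \ref{main}), and hence for all linear groups (Corollary \ref{linear}). No assumption on growth is made. Polynomial growth is part of the conclusion.

On groups of polynomial growth, the obstruction comes from the correctors of homogenisation theory. In the language of representations, these are harmonic cocycles which are not homomorphisms. Their absence is Shalom's property $H_T$ \cite{Sh}, whose relation to inequalities in the group $C^*$-algebra was studied by Ozawa \cite{Oz}. However, the lamplighter group and the lattices in Sol have property $H_T$ \cite{Sh}, so another obstruction is required.

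We first transfer the inequality from $\ell_p(G)$ to all orthogonal representations. Next, from an action by similarities without a fixed point, we build a representation in which the Laplacian behaves like $-d^2/dt^2$ on a half-line with a Dirichlet condition. Low energy states have a corner at the boundary, and second differences detect this corner. Finally, we show that every elementary amenable group which is not finite-by-nilpotent exhibits one of the two obstructions.

The second step is related to the work of Meyerovitch and Yadin \cite{MY}, who constructed harmonic functions of linear growth on solvable groups from affine actions over local fields. Our construction is variational, and applies to actions on any Hilbert space. The last step follows the scheme of Milnor \cite{Mi} and Chou \cite{Ch}. Their growth hypothesis is replaced by the theorem of Bieri, Neumann and Strebel \cite{BNS} and an averaging argument on a Stone--\v{C}ech boundary.

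\subsection{Difference operators on finitely generated groups}

Throughout, $G$ is a finitely generated group, and $\mu$ is a symmetric probability measure on $G$ whose support $S$ is finite and generates $G$. Let $\rho(g)f(x)=f(xg)$ be the right regular representation. Set
\[
\partial_g=\rho(g)-1,\qquad \Delta=1-\sum_{s\in S}\mu(s)s\in\R[G].
\]
On $\ell_p(G)$, we write $\Delta$ for $\rho(\Delta)$, and define $\Delta^{1/2}$ by the binomial series.

\begin{definition}
The Riesz transforms of order $k$ are bounded on $\ell_p(G)$ if there is a constant $C$ such that
\[
\|\partial_{s_1}\cdots\partial_{s_k}f\|_p\leqslant C\|\Delta^{k/2}f\|_p,\quad f\in\ell_p(G),\quad s_1,\dots,s_k\in S.
\]
To measure the failure of this estimate for $k=2$, we set
\[
\kappa_p(R)=\max_{s,s'\in S}\|\partial_s\partial_{s'}(\Delta+R^{-2})^{-1}\|_{\ell_p(G)\to\ell_p(G)},\quad R\geqslant1.
\]
\end{definition}

The operator $\Delta(\Delta+R^{-2})^{-1}$ has norm at most $2$ on $\ell_p(G)$. Thus $\kappa_p$ is bounded whenever the second order Riesz transforms are.

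\subsection{Classes of groups}

The elementary amenable groups form the smallest class which contains all finite and all abelian groups, and is closed under subgroups, quotients, extensions and directed unions. It contains all virtually solvable groups.

We write $\gamma_1(G)=G$, $\gamma_{k+1}(G)=[\gamma_k(G),G]$ for the lower central series, and $\zeta_k(G)$ for the upper central series. A group is \emph{finite-by-nilpotent} if some $\gamma_k(G)$ is finite. For finitely generated groups this is stronger than being virtually nilpotent, as the infinite dihedral group shows.

\subsection{Main Results}

Our first theorem is the discrete counterpart of the theorem of ter Elst, Robinson and Sikora, without the growth assumption.

\begin{theorem}\label{main}
Let $G$ be a finitely generated elementary amenable group and let $1<p<\infty$. The following are equivalent.
\begin{enumerate}[{\rm (i)}]
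\item The second order Riesz transforms are bounded on $\ell_p(G)$.
\item $\liminf_{R\to\infty}R^{-1/2}\kappa_p(R)=0$.
\item $G$ is finite-by-nilpotent.
\item The Riesz transforms of every order are bounded on $\ell_p(G)$.
\end{enumerate}
In particular, these conditions depend neither on $p$ nor on $\mu$.
\end{theorem}

Hence $\kappa_p(R)$ is either bounded or at least $cR^{1/2}$ for all large $R$. The exponent $\frac12$ is attained for $p=2$, see Example \ref{lamplighter}.

\begin{corollary}\label{linear}
Let $G$ be a finitely generated linear group over any field and let $1<p<\infty$. The second order Riesz transforms are bounded on $\ell_p(G)$ if and only if $G$ is non-amenable or finite-by-nilpotent.
\end{corollary}

We do not know whether Theorem \ref{main} holds for every amenable group. In that generality, we prove the following.

\begin{theorem}\label{amenable}
Let $G$ be a finitely generated amenable group. Suppose that $\liminf_{R\to\infty}R^{-1/2}\kappa_p(R)=0$ for some $1\leqslant p<\infty$. Then
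\begin{enumerate}[{\rm (i)}]
\item every $\gamma_k(G)$ is finitely generated;
\item every elementary amenable quotient of $G$ is finite-by-nilpotent;
\item every infinite quotient of $G$ has infinite abelianisation.
\end{enumerate}
\end{theorem}

\subsection{Structure of the paper}
\begin{itemize}
\item In Section \ref{prelim}, we fix notation and state the results which we quote.
\item In Section \ref{analysis}, we pass from $\ell_p(G)$ to arbitrary orthogonal representations, and prove the fixed point theorem (Theorem \ref{fixed}).
\item In Section \ref{algebra}, we derive its algebraic consequences, prove the main results, and discuss the lamplighter group.
\end{itemize}

\section{Preliminaries}\label{prelim}

\subsection{The group algebra}

Let $I\subset\R[G]$ be the augmentation ideal. If $\xi=\sum_g\xi_gg\in I^2$ and $\chi:G\to\R$ is a homomorphism, then
\begin{equation}\label{moments}
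\sum_g\xi_g=0,\qquad\sum_g\xi_g\chi(g)=0.
\end{equation}
By symmetry of $\mu$, we have $\Delta=\frac12\sum_s\mu(s)(s^{-1}-1)(s-1)\in I^2$.

Hilbert spaces are real unless stated otherwise. For an orthogonal representation $\pi$, we have $\|\pi(\Delta)^{1/2}f\|^2=\frac12\sum_s\mu(s)\|\pi(s)f-f\|^2$. Writing $g\in G$ as a word in $S$, we obtain
\begin{equation}\label{energy}
\|\pi(g)f-f\|\leqslant C_g\|\pi(\Delta)^{1/2}f\|.
\end{equation}

\subsection{Similarities and Gaussian kernels}

\begin{definition}
An affine action of $G$ on a Hilbert space $E$ is an \emph{action by similarities with character} $\chi$ if $\chi:G\to\R$ is a homomorphism and
\[
\|gx-gy\|=e^{-\chi(g)}\|x-y\|,\quad g\in G,\quad x,y\in E.
\]
\end{definition}

By Schoenberg's theorem \cite[Appendix C]{BHV}, there is a Hilbert space $\Kc$, densely spanned by unit vectors $\eb(x)$, $x\in E$, such that
\[
\langle\eb(x),\eb(y)\rangle=e^{-\|x-y\|^2}.
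\]
In particular,
\begin{equation}\label{lip}
\|\eb(x)-\eb(y)\|\leqslant\sqrt2\,\|x-y\|.
\end{equation}
The formula $U(a)\eb(x)=\eb(ax)$ defines an orthogonal representation $U$ of the isometry group of $E$. We denote by $\delta_t$ the dilation $x\mapsto e^{-t}x$ of $E$.

\subsection{Quoted results}

The first result is due to Alexopoulos \cite{Al02}, see also \cite{Du}.

\begin{theorem}\label{alex}
If $G$ is nilpotent, then the Riesz transforms of every order are bounded on $\ell_p(G)$ for $1<p<\infty$.
\end{theorem}

The second is due to Bieri, Neumann and Strebel \cite{BNS}; for this formulation, see \cite{St}. In a Cayley graph, we join $x$ to $xs$ for each generator $s$.

\begin{theorem}\label{bns}
Let $N$ be a group with a finite symmetric generating set, and let $K\supseteq[N,N]$ be a subgroup. Then $K$ is finitely generated if and only if, for every non-zero homomorphism $\chi:N\to\R$ vanishing on $K$, the set $\{\chi\geqslant0\}$ spans a connected subgraph of the Cayley graph of $N$.
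\end{theorem}

The third is Osin's refinement \cite{Os} of a theorem of Chou \cite{Ch}. Let $EG_0$ consist of the groups which are finite or abelian. Let $EG_{\alpha+1}$ consist of the directed unions of groups in $EG_\alpha$, and of the groups $H$ having a normal subgroup $M\in EG_\alpha$ with $H/M\in EG_0$. At limit ordinals, take unions. By induction, each $EG_\alpha$ is closed under subgroups.

\begin{theorem}\label{osin}
Every elementary amenable group belongs to some $EG_\alpha$.
\end{theorem}

We also use the theorem of Baer and Hall \cite{Ha}: a group is finite-by-nilpotent if and only if some term of its upper central series has finite index.

\section{A fixed point theorem for similarities}\label{analysis}

This section contains the analytic part of the proof. It concerns the following condition, which is meaningful for non-amenable groups as well.

\begin{definition}
Let $\kappa_*(R)$ be the least constant such that
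\begin{equation}\label{kappastar}
\|(\pi(s)-1)(\pi(s')-1)f\|\leqslant\kappa_*(R)\|(\pi(\Delta)+R^{-2})f\|
\end{equation}
for all orthogonal representations $(\pi,\Hc)$ of $G$, all $f\in\Hc$ and all $s,s'\in S$. We say that $(G,\mu)$ is \emph{regular} if $\liminf_{R\to\infty}R^{-1/2}\kappa_*(R)=0$.
\end{definition}

Regularity passes to every quotient of $G$, equipped with the image of $\mu$.

\begin{theorem}\label{fixed}
If $(G,\mu)$ is regular, then every action of $G$ on a Hilbert space by similarities with non-zero character has a fixed point.
\end{theorem}

In \ref{ss-transfer}, we compare $\kappa_*$ with $\kappa_p$. In \ref{ss-isom}, we treat isometric actions. In \ref{ss-wall} and \ref{ss-proof}, we prove Theorem \ref{fixed}.

\subsection{Transference}\label{ss-transfer}

The next lemma is an instance of a classical principle, see \cite{He,CW}.

\begin{lemma}\label{transfer}
If $G$ is amenable and $1\leqslant p<\infty$, then $\kappa_*(R)\leqslant\kappa_p(R)$.
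\end{lemma}

\begin{proof}
Fix $(\pi,\Hc)$ and $f\in\Hc$. Gaussian variables give a linear isometry $J$ from $\Hc$ into $L_p(\Omega)$, for some probability space $\Omega$. Let $(A_n)$ be a right F\o lner sequence in $G$, and set
\[
F_{n,\omega}(x)=1_{A_n}(x)\,J(\pi(x)f)(\omega),\quad x\in G,\quad\omega\in\Omega.
\]
For $\xi\in\R[G]$, we have
\begin{align*}
\int_\Omega\|\rho(\xi)F_{n,\omega}\|_p^p\,d\omega
&=\sum_{x\in G}\Big\|\sum_g\xi_g1_{A_n}(xg)\pi(g)f\Big\|^p\\
&=|A_n|\big(\|\pi(\xi)f\|^p+o(1)\big).
\end{align*}
Now integrate the inequality $\|\partial_s\partial_{s'}F_{n,\omega}\|_p^p\leqslant\kappa_p(R)^p\|(\Delta+R^{-2})F_{n,\omega}\|_p^p$ over $\Omega$, divide by $|A_n|$, and let $n\to\infty$.
\end{proof}

\subsection{Isometric actions}\label{ss-isom}

The following lemma says that regularity implies property $H_T$, compare \cite{Oz}.

\begin{lemma}\label{harmonic}
Let $(G,\mu)$ be regular. Suppose that $G$ acts on a Hilbert space $E$ by affine isometries with linear part $\pi_0$, and that $o\in E$ satisfies $o=\sum_s\mu(s)so$. Then $g\mapsto go-o$ is a homomorphism into the space of $\pi_0$-invariant vectors.
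\end{lemma}

\begin{proof}
Put $t=\log R$, $\pi(g)=U(\delta_tg\delta_t^{-1})$ and $f=\eb(o/R)$. For $\xi\in I$,
\[
\|\pi(\xi)f\|^2=\sum_{g,h}\xi_g\xi_he^{-\|go-ho\|^2/R^2}=\frac2{R^2}\Big\|\sum_g\xi_g\,go\Big\|^2+O(R^{-4}).
\]
For $\xi=\Delta$ the main term vanishes, so $\|(\pi(\Delta)+R^{-2})f\|=O(R^{-2})$. For $\xi=(s-1)(s'-1)$, we have $\sum_g\xi_g\,go=(\pi_0(s)-1)(s'o-o)$. By \eqref{kappastar}, the norm of this vector is $O((1+\kappa_*(R))/R)$, so it is zero. Thus each $s'o-o$ is invariant. The assertion follows from the identity $gho-o=\pi_0(g)(ho-o)+(go-o)$.
\end{proof}

\subsection{A representation with a boundary}\label{ss-wall}

Until the end of this section, $G$ acts on $E$ by similarities with character $\chi\neq0$ and \emph{without} a fixed point. Constants may depend on this action.

\begin{construction}\label{rep}
For a locally square integrable function $f:\R\to\Kc$, set
\[
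(\pi(g)f)(t)=U\big(\delta_t\,g\,\delta_{t+\chi(g)}^{-1}\big)f(t+\chi(g)).
\]
The argument of $U$ is an isometry, and $\pi(g)\pi(h)=\pi(gh)$. Hence $\pi$ restricts to an orthogonal representation on $\Hc=L_2(\R;\Kc)$. For $x\in E$, set $\eb_x(t)=\eb(e^{-t}x)$. Then, for a scalar function $\psi$,
\begin{equation}\label{action}
\pi(g)(\psi\,\eb_x)=\psi(\cdot+\chi(g))\,\eb_{gx}.
\end{equation}
\end{construction}

Fix $o\in E$. By \eqref{action}, for $\xi\in\R[G]$,
\begin{equation}\label{split}
\pi(\xi)(\psi\,\eb_o)=\Big(\sum_g\xi_g\psi(\cdot+\chi(g))\Big)\eb_o+\sum_g\xi_g\psi(\cdot+\chi(g))(\eb_{go}-\eb_o).
\end{equation}
By \eqref{lip}, $\|\eb_{go}(t)-\eb_o(t)\|\leqslant C_ge^{-t}$. So, for large $t$, the group acts on the functions $\psi\,\eb_o$ almost by translations.

Let $\phi(t)=\max(t,0)$, and set
\[
u=\phi\,\eb_o,\qquad w=\pi(\Delta)u.
\]
The function $u$ is not in $\Hc$. To truncate it, fix a smooth function $\eta$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Set $\phi_R(t)=\phi(t)\eta(t/R)$ and $u_R=\phi_R\,\eb_o$.

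\begin{lemma}\label{truncation}
Let $\xi\in I^2$. Then $\pi(\xi)u$ vanishes on a left half-line and satisfies $\|(\pi(\xi)u)(t)\|\leqslant C(1+|t|)e^{-t}$. In particular, $\pi(\xi)u\in\Hc$. Moreover,
\[
\|\pi(\xi)u-\pi(\xi)u_R\|_\Hc\leqslant CR^{-1/2},\qquad\|u_R\|_\Hc\leqslant CR^{3/2}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{split} with $\psi=\phi$. By \eqref{moments}, the first term is bounded and compactly supported. The second term vanishes on a left half-line and is $O((1+|t|)e^{-t})$.

Next, apply \eqref{split} with $\psi=\phi-\phi_R$. This function is smooth and vanishes for $t\leqslant R$. Its second derivative is $O(R^{-1})$ and is supported in $[R,2R]$. By \eqref{moments} and Taylor's formula, the first term is $O(R^{-1})$ on an interval of length $O(R)$, and is zero elsewhere. The second term is $O((1+|t|)e^{-t})$ and vanishes for $t\leqslant R-C$. Both have norm $O(R^{-1/2})$. The bound on $u_R$ is immediate.
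\end{proof}

The absence of a fixed point enters only through the next lemma. It plays the role of Hardy's inequality on a half-line.

\begin{lemma}\label{hardy}
There is a constant $C$ such that
\[
|\langle w,f\rangle|\leqslant C\|\pi(\Delta)^{1/2}f\|,\quad f\in\Hc.
\]
\end{lemma}

\begin{proof}
By \eqref{action}, $w$ is a finite sum $\sum_j\psi_j\eb_{x_j}$, where each $\psi_j$ vanishes on a left half-line and $|\psi_j(t)|\leqslant C(1+|t|)$.

Choose $g_0\in G$ with $\chi(g_0)>0$. It is a strict contraction of $E$, so it has a unique fixed point. This point is not fixed by $G$. Hence some conjugate $g_1$ of $g_0$ has a different fixed point. Let $B$ be an open ball containing both fixed points and all $x_j$. After replacing $g_0$ and $g_1$ by the same large power, we have
\[
g_0B\cup g_1B\subset B,\quad c:=\dist(g_0B,g_1B)>0,\quad L:=\chi(g_0)=\chi(g_1)>0.
\]
Set $A=\frac12(\pi(g_0)+\pi(g_1))$. We claim that $\sum_n\|A^nw\|<\infty$.

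For $\alpha\in\{0,1\}^n$, write $g_\alpha=g_{\alpha_1}\cdots g_{\alpha_n}$. By \eqref{action},
\[
\big(A^n(\psi\,\eb_x)\big)(t-nL)=\psi(t)\,v_n(t,x),\quad v_n(t,x)=2^{-n}\sum_\alpha\eb(e^{nL-t}g_\alpha x).
\]
Let $x\in B$ and $t\leqslant nL/4$. If $\alpha$ and $\beta$ first differ at a place $i\leqslant n/2$, then $\|g_\alpha x-g_\beta x\|\geqslant ce^{-(i-1)L}$, and therefore
\[
e^{nL-t}\|g_\alpha x-g_\beta x\|\geqslant ce^{nL/4}.
\]
The remaining pairs $(\alpha,\beta)$ form a proportion $2^{-\lfloor n/2\rfloor}$ of all pairs. Thus
\[
\|v_n(t,x)\|^2\leqslant2^{-\lfloor n/2\rfloor}+\exp(-c^2e^{nL/2})\leqslant C2^{-n/2}.
\]
Summing over $j$, we get
\[
\|A^n(w1_{(-\infty,nL/4]})\|\leqslant C(1+n)^{3/2}2^{-n/4}.
\]
On the other hand, $\|A\|\leqslant1$, and so Lemma \ref{truncation} gives
\[
\|A^n(w1_{(nL/4,\infty)})\|\leqslant C(1+n)e^{-nL/4}.
\]
This proves the claim.

Let $z=\sum_{n\geqslant0}A^nw\in\Hc$. Then $w=(1-A)z$, so
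\[
|\langle w,f\rangle|\leqslant\|z\|\max_{i=0,1}\|f-\pi(g_i^{-1})f\|.
\]
It remains to apply \eqref{energy}.
\end{proof}

We now correct $u$ to an almost harmonic function.

\begin{lemma}\label{corrector}
Let $k_R=(\pi(\Delta)+R^{-2})^{-1}w$. Then $\|k_R\|\leqslant CR$. For every $g\in G$, the vectors $(\pi(g)-1)k_R$ converge in $\Hc$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Let $\nu$ be the spectral measure of $w$ for $\pi(\Delta)$. Lemma \ref{hardy} with $f=k_R$ gives
\[
\int\frac{d\nu(\lambda)}{\lambda+R^{-2}}\leqslant C\Big(\int\frac{\lambda\,d\nu(\lambda)}{(\lambda+R^{-2})^2}\Big)^{1/2}\leqslant C\Big(\int\frac{d\nu(\lambda)}{\lambda+R^{-2}}\Big)^{1/2}.
\]
Letting $R\to\infty$, we find that $\nu(\{0\})=0$ and $\int\lambda^{-1}d\nu<\infty$. The first assertion follows, since $(\lambda+R^{-2})^{-2}\leqslant R^2\lambda^{-1}$. By dominated convergence, $\pi(\Delta)^{1/2}k_R$ converges in $\Hc$. The second assertion follows from \eqref{energy}.
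\end{proof}

\subsection{Proof of the fixed point theorem}\label{ss-proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
Suppose that there is no fixed point, and set $f_R=u_R-k_R\in\Hc$. By Lemma \ref{truncation},
\[
\|(\pi(\Delta)+R^{-2})f_R\|=\|\pi(\Delta)u_R-w+R^{-2}u_R\|\leqslant CR^{-1/2}.
\]
Fix $s\in S$ with $\chi(s)\neq0$. By \eqref{kappastar} and regularity,
\begin{equation}\label{liminf}
\liminf_{R\to\infty}\|(\pi(s)-1)^2f_R\|=0.
\end{equation}

Consider the locally square integrable function
\[
b=(\pi(s)-1)u-\lim_{R\to\infty}(\pi(s)-1)k_R.
\]
By Lemmas \ref{truncation} and \ref{corrector}, $(\pi(s)-1)^2f_R\to(\pi(s)-1)b$ in $\Hc$. Hence \eqref{liminf} gives $\pi(s)b=b$. In particular, $t\mapsto\|b(t)\|$ is periodic with period $|\chi(s)|$.

By \eqref{split} with $\xi=s-1$, we also have
\begin{equation}\label{corner}
b-\chi(s)1_{(0,\infty)}\eb_o\in\Hc.
\end{equation}
Thus the periodic function $\|b(\cdot)\|$ is square integrable on $(-\infty,0)$, which forces $b=0$. Now \eqref{corner} says that $1_{(0,\infty)}\eb_o\in\Hc$. This is false, because $\|\eb_o(t)\|=1$ for all $t$.
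\end{proof}

\section{From fixed points to nilpotence}\label{algebra}

In \ref{ss-lcs}, we show that the lower central series of a regular amenable group consists of finitely generated subgroups. In \ref{ss-poly}, we treat virtually polycyclic groups. In \ref{ss-main}, we combine the two to prove the main results. In \ref{ss-example}, we show that the exponent is sharp.

\subsection{The lower central series}\label{ss-lcs}

Let $N$ be a finitely generated group, and let $\chi:N\to\R$ be a non-zero homomorphism. For $x,y\in N$, set
\[
m(x,y)=\sup_{P}\min_{z\in P}\chi(z),
\]
where $P$ runs over the paths from $x$ to $y$ in the Cayley graph. Then $m$ is symmetric, $m(x,y)\leqslant\min(\chi(x),\chi(y))$, and
\begin{equation}\label{ultra}
m(gx,gy)=m(x,y)+\chi(g),\qquad m(x,z)\geqslant\min(m(x,y),m(y,z)).
\end{equation}
This function describes a tree on which $N$ acts, as in Brown \cite{Br}. We call $\chi$ \emph{separating} if $\{\chi\geqslant0\}$ spans a disconnected subgraph.

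\begin{lemma}\label{rays}
If $\chi$ is separating, then there are $x_n,y_n\in N$ such that $\chi(x_n)\to\infty$, $\chi(y_n)\to\infty$ and $m(x_n,y_n)\leqslant0$.
\end{lemma}

\begin{proof}
Take $x,y$ in different components of $\{\chi\geqslant0\}$, and a generator $s$ with $\chi(s)>0$. The points $x_n=xs^n$ and $y_n=ys^n$ lie in the components of $x$ and $y$ respectively.
\end{proof}

\begin{lemma}\label{derived}
If $(G,\mu)$ is regular, then $[G,G]$ is finitely generated.
\end{lemma}

\begin{proof}
Otherwise, Theorem \ref{bns} gives a separating $\chi:G\to\R$. For $t\in\R$, take a Hilbert space with an orthonormal basis indexed by the components of $\{\chi>t\}$. Let $\Phi_t(x)$ be the basis vector of the component containing $x$ if $\chi(x)>t$, and $0$ otherwise. Then
\[
d(x,y)^2:=2\int_\R\|\Phi_t(x)-\Phi_t(y)\|^2e^{-2t}\,dt=2e^{-2m(x,y)}-e^{-2\chi(x)}-e^{-2\chi(y)}
\]
is a kernel of conditionally negative type. So there is a map $\iota$ from $G$ to a Hilbert space $E$, with dense affine span, such that $\|\iota(x)-\iota(y)\|=d(x,y)$ \cite[Appendix C]{BHV}.

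By \eqref{ultra}, $d(gx,gy)=e^{-\chi(g)}d(x,y)$. Hence left translations extend to an action on $E$ by similarities with character $\chi$. By Theorem \ref{fixed}, it has a fixed point $z$. Then $\|\iota(x)-z\|=e^{-\chi(x)}\|\iota(1)-z\|$ for all $x$. For the points of Lemma \ref{rays}, this gives $d(x_n,y_n)\to0$. But the formula for $d$ gives $\liminf d(x_n,y_n)^2\geqslant2$.
\end{proof}

Amenability carries finite generation down the series.

\begin{lemma}\label{series}
Let $G$ be amenable. If $[G,G]$ is finitely generated, then so is every $\gamma_k(G)$.
\end{lemma}

\begin{proof}
Let $k\geqslant2$. Suppose that $N=\gamma_k(G)$ is finitely generated and $\gamma_{k+1}(G)$ is not. By Theorem \ref{bns}, there is a separating $\chi:N\to\R$ which vanishes on $[N,G]$. Thus $\chi$ is invariant under conjugation by $G$. We shall extend $\chi$ to a homomorphism $G\to\R$. Since $N\subseteq[G,G]$ and $\chi\neq0$, this is a contradiction.

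Let $G$ act on $X=N\times N$ by simultaneous conjugation, and set
\[
c(g,z)=m(g\cdot z)-m(z),\quad g\in G,\quad z\in X.
\]
Then $c(gh,z)=c(g,h\cdot z)+c(h,z)$. Conjugation by $g$ preserves $\chi$, and sends adjacent points of $N$ to points at bounded distance. Hence $c(g,\cdot)$ is bounded below. The same holds for $g^{-1}$, so $c(g,\cdot)$ is bounded.

Set $r(x,y)=\min(\chi(x),\chi(y))-m(x,y)\geqslant0$. By Lemma \ref{rays}, $r$ is unbounded. Also $r(g\cdot z)-r(z)=-c(g,z)$ is bounded for each $g$. Extend the action of $G$, the functions $c(g,\cdot)$ and the function $r:X\to[0,\infty]$ continuously to the Stone--\v{C}ech compactification $\beta X$. The set $Y=\{r=\infty\}\subset\beta X$ is non-empty, compact and $G$-invariant. By amenability, it carries an invariant probability measure $\lambda$. The function
\[
\widetilde\chi(g)=\int_Yc(g,z)\,d\lambda(z)
\]
is then a homomorphism on $G$.

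Let $g\in N$. There is a constant $C_g$ such that $m(gx,gxg^{-1})\geqslant\chi(gx)-C_g$ for all $x\in N$. If $r(x,y)>C_g$, then both $m(gx,gxg^{-1})$ and $m(gy,gyg^{-1})$ exceed $m(gx,gy)$. In this case, \eqref{ultra} gives
\[
m(gxg^{-1},gyg^{-1})=m(gx,gy)=m(x,y)+\chi(g).
\]
Therefore $c(g,\cdot)=\chi(g)$ on $Y$, and $\widetilde\chi$ extends $\chi$.
\end{proof}

\subsection{Virtually polycyclic groups}\label{ss-poly}

Both parts of the next lemma are classical; for the first, see \cite{Ro}. We include the short proofs.

\begin{lemma}\label{irreps}
Let $Q$ be a finitely generated finite-by-nilpotent group. Let $(\tau,W)$ be a non-trivial irreducible complex representation of $Q$ of finite dimension $n$. Then
\begin{enumerate}[{\rm (i)}]
\item $H^i(Q,W)=0$ for all $i\geqslant0$;
\item there are a homomorphism $\chi:Q\to\R$ and an inner product on $W$ for which every $e^{\chi(g)}\tau(g)$ is unitary.
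\end{enumerate}
\end{lemma}

\begin{proof}
All subgroups of $Q$ are finitely generated, and some $\zeta_j(Q)$ has finite index.

We prove (i) by induction on $j$. If $j=0$, then $Q$ is finite and the assertion is clear. Otherwise, the centre $Z$ acts on $W$ by a character. If this character is non-trivial, then $H^*(Z,W)=0$. If it is trivial, then each $H^i(Z,W)=H^i(Z,\C)\otimes W$ is a finite sum of copies of $W$ as a $Q/Z$-module, and the induction hypothesis applies. In both cases, the Hochschild--Serre spectral sequence gives (i).

For (ii), set $\chi=-\frac1n\log|\det\tau|$, and let $\Gamma$ be the image of $e^\chi\tau$. Its centre consists of scalars of modulus $1$. If $x\in\zeta_2(\Gamma)$ and $y\in\Gamma$, then $[x,y]$ is a scalar of determinant $1$. So $[x^n,y]=[x,y]^n=1$, and $\zeta_2(\Gamma)/\zeta_1(\Gamma)$ has exponent dividing $n$. For $x\in\zeta_{i+1}(\Gamma)$, we have $[x^n,y]\equiv[x,y]^n$ modulo $\zeta_{i-1}(\Gamma)$. By induction, every $\zeta_{i+1}(\Gamma)/\zeta_i(\Gamma)$ with $i\geqslant1$ has exponent dividing $n$, and is therefore finite. Thus the centre has finite index in $\Gamma$. Hence $\Gamma$ is bounded, and preserves an inner product.
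\end{proof}

\begin{lemma}\label{polycyclic}
If $G$ is virtually polycyclic and $(G,\mu)$ is regular, then $G$ is finite-by-nilpotent.
\end{lemma}

\begin{proof}
Suppose not. The group $G$ satisfies the ascending chain condition on subgroups. After passing to a quotient, we may assume that $G$ is not finite-by-nilpotent but all its proper quotients are.

Being infinite, $G$ has a non-trivial free abelian normal subgroup. Choose one, $A$, of least rank. Then $Q=G/A$ is finite-by-nilpotent, and $A\otimes\Q$ is an irreducible $\Q[Q]$-module. By the theorem of Baer and Hall, $A$ is not central. So $A\otimes\Q$ has no non-zero coinvariants, and neither has $A\otimes\C$. Let $(\tau,W)$ be an irreducible quotient of $A\otimes\C$. It is non-trivial, and the natural map $A\to W$ is non-zero.

In the exact sequence
\[
H^1(G,W)\to\operatorname{Hom}(A,W)^Q\to H^2(Q,W),
\]
the last term vanishes by Lemma \ref{irreps} (i). Hence the map $A\to W$ extends to a cocycle $b$ on $G$. The affine action $gx=\tau(g)x+b(g)$ has no fixed point, since some element of $A$ acts by a non-zero translation. By Lemma \ref{irreps} (ii), it is an action by similarities. By Theorem \ref{fixed}, its character is zero.

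Thus $\tau$ is unitary, finite dimensional, and has no non-zero invariant vector. So $\tau(\Delta)$ is invertible, and there is $o\in W$ with $o=\sum_s\mu(s)so$. By Lemma \ref{harmonic}, $o$ is a fixed point. This is a contradiction.
\end{proof}

\subsection{Proofs of the main results}\label{ss-main}

\begin{lemma}\label{elementary}
If $G$ is elementary amenable and $(G,\mu)$ is regular, then $G$ is finite-by-nilpotent.
\end{lemma}

\begin{proof}
Set $G_0=G$. For $n\geqslant1$, let $G_n$ be the commutator subgroup of the intersection of all subgroups of index at most $n$ in $G_{n-1}$. Each $G_n$ is normal in $G$.

We claim that $G_n$ is finitely generated and $G/G_n$ is finite-by-nilpotent. Assume this for $n-1$. Then $G_{n-1}/G_n$ is finitely generated and virtually abelian, so $G/G_n$ is virtually polycyclic. By Lemma \ref{polycyclic}, it is finite-by-nilpotent. Hence $G_n\cap\gamma_k(G)$ has finite index in $\gamma_k(G)$ for some $k$. It is finitely generated by Lemmas \ref{derived} and \ref{series}. The quotient $G_n/(G_n\cap\gamma_k(G))$ embeds in a finitely generated nilpotent group, so it is finitely generated too. This proves the claim.

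By Theorem \ref{osin}, there is a least ordinal $\alpha$ such that $G_n\in EG_\alpha$ for some $n$. It is not a limit ordinal. If $\alpha=0$, put $M=\{1\}$. If $\alpha=\beta+1$, then the finitely generated group $G_n$ is not a directed union of groups in $EG_\beta$. So it has a normal subgroup $M\in EG_\beta$ with $G_n/M\in EG_0$.

In either case $G_n/M$ is abelian or finite. If it is abelian, then $G_{n+1}\subseteq M$. If it is finite, then $G_l\subseteq M$ for $l>\max(n,|G_n/M|)$. By minimality of $\alpha$, we must have $\alpha=0$. Thus some $G_l$ is trivial, and the claim completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{amenable}]
By Lemma \ref{transfer}, $(G,\mu)$ is regular, and so are its quotients. Assertion (i) follows from Lemmas \ref{derived} and \ref{series}, and (ii) from Lemma \ref{elementary}.

For (iii), we use a theorem of Mok and of Korevaar and Schoen, see \cite{LP}. It says that an infinite finitely generated amenable group has an isometric action on a Hilbert space with a point $o$ which satisfies $o=\sum_s\mu(s)so$ and is not fixed. Applied to an infinite quotient of $G$, Lemma \ref{harmonic} then gives a non-zero homomorphism into a vector space.
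\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implications (iv)$\Rightarrow$(i)$\Rightarrow$(ii) are immediate, and (ii)$\Rightarrow$(iii) is contained in Theorem \ref{amenable}.

Assume (iii). Let $F$ be a finite normal subgroup with $G/F$ nilpotent. The projection $\Pi=|F|^{-1}\sum_{h\in F}\rho(h)$ is contractive on every $\ell_q(G)$ and commutes with $\rho(G)$. Its range is identified with $\ell_p(G/F)$, where the required estimates hold by Theorem \ref{alex}.

If $f\in\ell_2(G)$ and $\Pi f=0$, then $\|f\|_2\leqslant C\|\Delta^{1/2}f\|_2$ by \eqref{energy}. Hence the norm of $(1-\frac12\Delta)^n(1-\Pi)$ on $\ell_2(G)$ decays exponentially. On $\ell_1(G)$ and $\ell_\infty(G)$, this norm is at most $2$. By interpolation, it decays exponentially on $\ell_p(G)$. So $\Delta$, and with it every $\Delta^{k/2}$, is invertible on $\ker\Pi\subset\ell_p(G)$. This gives the estimates on $\ker\Pi$, and (iv) follows.
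\end{proof}

\begin{proof}[Proof of Corollary \ref{linear}]
If $G$ is non-amenable, then $\Delta$ is invertible on $\ell_2(G)$ by Kesten's theorem. By the interpolation argument above, it is invertible on $\ell_p(G)$. If $G$ is amenable, then it is virtually solvable by the Tits alternative \cite{Ti}, and Theorem \ref{main} applies.
\end{proof}

\subsection{Example}\label{ss-example}

\begin{example}\label{lamplighter}
Let $G=(\Z/2)\wr\Z$, with lamp generator $a$ and shift $t$. Let $\mu(a)=\frac12$ and $\mu(t^{\pm1})=\frac14$. Then, for all large $R$,
\[
cR^{1/2}\leqslant\kappa_2(R)\leqslant CR^{1/2}.
\]
\end{example}

\begin{proof}
The lower bound follows from Theorem \ref{main}. For the upper bound, take the Fourier transform on the lamp subgroup. It decomposes $\rho$ into representations on $\ell_2(\Z)$ indexed by subsets $\Omega\subseteq\Z$, almost all of which are non-empty. Here $t$ acts by the shift $T$, and $a$ acts by $1-2\cdot1_\Omega$. Thus $\Delta$ acts by
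\[
H=\tfrac14(2-T-T^{-1})+1_\Omega.
\]
Let $d=\dist(\cdot,\Omega)$ and $\Omega'=\{d\leqslant1\}$. A second difference of $f$ which involves $a$ has norm at most $4\|1_{\Omega'}f\|_2$. The others have norm $\|(2-T-T^{-1})f\|_2\leqslant4\|Hf\|_2+4\|1_\Omega f\|_2$. So it suffices to show that
\[
\|1_{\Omega'}(H+R^{-2})^{-1}\|_{\ell_2(\Z)\to\ell_2(\Z)}\leqslant7R^{1/2}.
\]

The matrix of $(H+R^{-2})^{-1}$ is symmetric and has non-negative entries. Consider the bounded functions
\[
q_1=7-4\cdot1_\Omega,\qquad q_2=4R^2(1-e^{-d/R})+3R.
\]
Directly, $(H+R^{-2})q_1\geqslant1_{\Omega'}$. Hence the column sums of $1_{\Omega'}(H+R^{-2})^{-1}$ are at most $7$.

A point with $d\geqslant1$ has one neighbour at distance $d-1$ from $\Omega$, and the other at distance at most $d+1$. At such a point,
\[
(H+R^{-2})q_2\geqslant e^{-d/R}+4(1-e^{-d/R})\geqslant1.
\]
On $\Omega$, we have $(H+R^{-2})q_2\geqslant-2R+3R\geqslant1$. Since $q_2\leqslant7R$ on $\Omega'$, the row sums are at most $7R$. Schur's test completes the proof.
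\end{proof}

\end{document}
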